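\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\Stat}{\mathrm{Stat}}
\newcommand{\Sc}{\mathrm{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Capa}{Cap}

\begin{document}

\title[The Buchdahl Inequality without symmetry]{The Buchdahl Inequality and black hole hair for static manifolds without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp Buchdahl--Andr\'easson bound $2m/r<8/9$ for static bodies with no symmetry, assuming that the energy density is nonnegative and bounds the trace of the pressure. The bound holds for the Hawking mass and area radius of every connected surface enclosing the matter, and also for the ADM mass and electrostatic capacitance of the body. The same estimates give a sharp no-short-hair theorem for static black holes with no symmetry, and they exclude static scalar hair for every nonnegative potential. The proofs combine the pinching of the Hawking mass with a variational characterization of the lapse.
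\end{abstract}

\maketitle

\section{Introduction}

The Buchdahl Inequality says that a static, rotationally symmetric star of mass $m$ and area radius $r$ has
\begin{equation}\label{buchdahl}
\frac{2m}{r}<\frac89 .
\end{equation}
There is therefore a definite gap between stars in equilibrium and black holes, for which $2m/r=1$. The classical proofs analyze ordinary differential equations. They leave open whether the gap is a consequence of gravity alone, or whether a body could narrow it by giving up its symmetry.

H.\ Buchdahl proved \eqref{buchdahl} for perfect fluids whose density does not increase outward \cite{Buchdahl}. H.\ Andr\'easson removed both assumptions \cite{Andreasson}. He showed that if the energy density $\rho$ and the radial pressure are nonnegative, and the pressure tensor satisfies $\tr p\le\Omega\rho$, then every symmetric sphere obeys the sharp bound $2m/r\le 1-(1+2\Omega)^{-2}$. P.\ Karageorgis and J.\ Stalker found another proof \cite{KS}. For perfect fluids with a monotone equation of state, rotational symmetry is a theorem of A.\ Masood-ul-Alam \cite{Masood}. For general matter it is a real restriction: Andr\'easson, M.\ Kunze and G.\ Rein constructed static Einstein--Vlasov solutions that are only axially symmetric \cite{AKR}.

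The same restriction appears in the study of matter outside a horizon. D.\ N\'u\~nez, H.\ Quevedo and D.\ Sudarsky proved that rotationally symmetric hair obeying the weak energy condition and $\tr p\le\rho$ must extend to $3/2$ times the horizon radius, and they proposed a general no-short-hair conjecture \cite{NQS}. S.\ Hod related this radius to the photon sphere \cite{Hod1} and found that rotating black holes can violate the bound \cite{Hod2}. Static hair without rotational symmetry does occur \cite{KK}. For scalar fields, J.\ Bekenstein's argument \cite{Bek1} needs no symmetry but requires a convexity-type condition on the potential. The theorems of M.\ Heusler, Bekenstein and Sudarsky \cite{Heusler,Bek2,Sudarsky} allow every nonnegative potential but assume rotational symmetry. See \cite{CCH} for a survey.

In this article we treat all three problems without symmetry. We need two definitions.

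\begin{defn}\label{def-stat}
A \emph{static triple} $(M,g,N)$ is a connected, oriented, complete Riemannian $3$-manifold with compact, possibly empty boundary, together with a smooth function $N$ that is positive in the interior and zero on $\partial M$. The energy density $\rho$ and pressure tensor $p$ of the spacetime metric $-N^2dt^2+g$ are required to be smooth up to $\partial M$. We also require an end $E$, diffeomorphic to the complement of a ball in $\rr^3$, on which
\begin{equation}\label{AF}
g_{ij}=\Big(1+\frac{2m}{|x|}\Big)\delta_{ij}+O_3(|x|^{-1-\epsilon}),\qquad
N=1-\frac{m}{|x|}+O_2(|x|^{-1-\epsilon})
\end{equation}
for some $\epsilon\in(0,1)$. Given $\Omega\ge0$, let $\Stat_\Omega$ be the class of static triples with
\begin{equation}\label{energy}
\rho\ge0\qquad\text{and}\qquad \tr p\le\Omega\rho .
\end{equation}
A static triple is a \emph{star contained in $K$} if $\partial M$ is empty, $E$ is the only end, $\rho\not\equiv0$, and $\rho$ and $p$ vanish outside the compact smooth domain $K$.
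\end{defn}

The expansions \eqref{AF} are the usual ones for an isolated static system. That the ADM mass $m$ appears in both is a consequence of the field equations \cite{Beig}. Vlasov matter and Yang--Mills fields satisfy \eqref{energy} with $\Omega=1$, and the dominant energy condition gives $\Omega=3$. The boundary consists of the nondegenerate horizons. Degenerate horizons appear as further ends, about which we assume nothing.

\begin{defn}
For a closed surface $\Sigma$ with mean curvature $H$, set
\begin{equation}
r(\Sigma)=\sqrt{\frac{|\Sigma|}{4\pi}},\qquad W(\Sigma)=\frac1{16\pi}\int_\Sigma H^2,\qquad m_H(\Sigma)=\frac{r(\Sigma)}2\big(1-W(\Sigma)\big).
\end{equation}
The \emph{capacity} and the \emph{electrostatic radius} of a compact domain $K$ are
\begin{equation}
\Capa(K)=\inf\frac1{4\pi}\int|\nabla f|^2,\qquad r_e(K)=\inf\frac1{4\pi}\int\frac{|\nabla f|^2}{N},
\end{equation}
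where $f$ is locally Lipschitz, vanishes on $K$, and tends to $1$ at infinity.
\end{defn}

The number $r_e(K)$ is the capacitance of $K$ as measured with a test Maxwell field. If $K$ is a symmetric ball containing a rotationally symmetric star, then $m_H(\partial K)=m$ and $r_e(K)=r(\partial K)$. So each of the next two theorems reduces to \eqref{buchdahl} in that case when $\Omega=1$.

\begin{thm}\label{thm-hawking}
Let $(M,g,N)\in\Stat_\Omega$ be a star contained in $K$. If $M$ is diffeomorphic to $\rr^3$ and $\Sigma=\partial K$ is connected, then
\begin{equation}
\frac{2m_H(\Sigma)}{r(\Sigma)}<1-\frac1{(1+2\Omega)^2}.
\end{equation}
\end{thm}

The surface need not be convex, outer-minimizing, or a level set of $N$. For the ADM mass we can also drop the topological hypotheses.

\begin{thm}\label{thm-adm}
Let $(M,g,N)\in\Stat_\Omega$ be a star contained in $K$. Then
\begin{equation}\label{adm}
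m<\frac{2\Omega}{1+2\Omega}\Capa(K)\qquad\text{and}\qquad \frac{2m}{r_e(K)}<1-\frac1{(1+2\Omega)^2}.
\end{equation}
\end{thm}

These constants are sharp for every $\Omega>0$, by Example~\ref{ex-shell}. Theorem~\ref{thm-precise} is a stronger statement that also controls the case of near-equality.

We measure the length of hair by the capacitary potential of the horizon. This is the smallest nonnegative harmonic function $h$ that vanishes on $\partial M$ and tends to $1$ in $E$. In Schwarzschild space $h=\sqrt{1-2m/r}$, so the photon sphere $r=3m$ is the level set $h=1/\sqrt3$.

\begin{thm}\label{thm-hair}
If $(M,g,N)\in\Stat_\Omega$ and $\rho\not\equiv0$, then there is a point of $M$ at which
\begin{equation}
\rho>0\qquad\text{and}\qquad h>\frac1{\sqrt{1+2\Omega}} .
\end{equation}
\end{thm}

This constant is also sharp, by Example~\ref{ex-hair}. The proof bounds a weighted average of $h^2$ over the matter, so it carries information for hair that extends to infinity as well. Since $h\le1$, the case $\Omega=0$ allows no hair at all.

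\begin{cor}\label{cor-scalar}
Suppose that the matter of a static triple is a time-independent, minimally coupled scalar field with values in a Riemannian manifold and with a nonnegative potential. Then the field is constant and the spacetime is vacuum. If $M$ has one end and nonempty boundary, then it is a Schwarzschild exterior.
\end{cor}

Proposition~\ref{prop-pinch} below resembles the argument of D.\ Lee and C.\ Sormani \cite{LS} on near-equality in the Penrose Inequality. They trap the Hawking mass between its values at the inner boundary and at infinity, and use this to compare the metric with a Schwarzschild metric through the map that preserves area radius. They also show that their comparison of lengths fails without symmetry. A comparison of Dirichlet energies survives, by work of G.\ Huisken and T.\ Ilmanen \cite{HI} and of H.\ Bray and P.\ Miao \cite{BrayMiao}. This is the comparison a static problem needs, because the lapse exhibits $m$ as the minimum of an energy. We apply it to $g$, and we apply its limiting cases to the scalar-flat metric conformal to $g$. The mass is then trapped between two energies. The new step is to compare these sharply, using the test functions \eqref{test1} and \eqref{test2}.

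Applying the Positive Mass Theorem to a conformal change of a static metric is the method of G.\ Bunting and Masood-ul-Alam \cite{BM}, which R.\ Beig and W.\ Simon developed for fluids \cite{BeigSimon,Simon}. Their conformal factors are functions of $N$, and the factor $(1+N)/2$ already shows that $N\ge(1+2\Omega)^{-1}$ at some point of the matter of a star. Lemma~\ref{lem-lower} below is a version of Bray's mass-capacity inequality \cite[Theorem 9]{Bray}. To our knowledge, the four results above are new without rotational symmetry.

The last section contains the examples and a bound for convex level sets of $N$ inside the matter. It also states what we do not obtain, namely the constant $8/9$ for arbitrary interior surfaces and a bound on hair in terms of area.

\section{Basic facts about $\Stat_\Omega$}

\subsection{The field equations}

The Einstein equations for a static triple are
\begin{equation}\label{einstein}
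16\pi\rho=\Sc,\qquad 8\pi p=\Ric-\frac{\Sc}2\,g-\frac{\nabla^2N}{N}+\frac{\Delta N}{N}\,g,
\end{equation}
where $\Sc$ is the scalar curvature of $g$. Throughout the paper we write
\begin{equation}
V=\frac{\Sc}8=2\pi\rho,\qquad q=4\pi(\rho+\tr p),\qquad k=2+2\Omega .
\end{equation}
The trace of \eqref{einstein} and the hypothesis \eqref{energy} become
\begin{equation}\label{basic}
\Delta N=qN,\qquad V\ge0,\qquad q\le kV .
\end{equation}
By \eqref{AF}, both $V$ and $q$ are $O(|x|^{-3-\epsilon})$ on $E$. Along $\partial M$, the Hopf lemma gives $\nabla N\ne0$ and \eqref{einstein} gives $\nabla^2N=0$. Hence $\partial M$ is totally geodesic.

\subsection{Conformal factors}\label{potentials}

Exhaust $M$ by closed connected smooth domains $M_j$, each containing $\partial M$ and equal to the union of $E$ and a compact set. If $E$ is the only end, take $M_j=M$. Since $V\ge0$, there are unique solutions on $M_j$ of
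\begin{equation}
\Delta\varphi_j=V\varphi_j,\qquad \Delta\psi_j=V\psi_j,\qquad \Delta h_j=0
\end{equation}
that tend to $1$ in $E$, vanish on $\partial M_j\setminus\partial M$, and satisfy $\partial_\nu\varphi_j=\psi_j=h_j=0$ on $\partial M$. Extend them by zero. By the maximum principle they increase with $j$. They converge, smoothly on compact sets, to solutions $\varphi$, $\psi$ and $h$ on $M$ with
\begin{equation}\label{order}
0\le\psi\le\varphi\le1,\qquad \psi\le h\le1,\qquad \varphi>0 .
\end{equation}
This $h$ is the function in Theorem~\ref{thm-hair}. If $\partial M$ is empty, then $\psi=\varphi$.

Standard asymptotic analysis on $E$ gives constants $A$, $B$ and $\epsilon'>0$ such that
\begin{equation}
\varphi=1-\frac A{|x|}+O_2(|x|^{-1-\epsilon'}),\qquad \psi=1-\frac B{|x|}+O_2(|x|^{-1-\epsilon'}).
\end{equation}
Let $A_j$ be the corresponding constant for $\varphi_j$. Integrating by parts,
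\begin{equation}\label{Aj}
4\pi A_j=\int_M|\nabla\varphi_j|^2+V\varphi_j^2 .
\end{equation}
The number $4\pi A_j$ is also the flux of $\nabla\varphi_j$ through a fixed coordinate sphere plus the integral of $V\varphi_j$ outside that sphere. Therefore $A_j\to A$.

\subsection{Pinching the Hawking mass}

Consider a rotationally symmetric metric $ds^2+r(s)^2g_{S^2}$ with $\Sc\ge0$ and $r$ increasing. If the inner boundary has Hawking mass $\mu$, then Geroch monotonicity gives
\begin{equation}\label{pinch-sym}
1-\frac{2m}r\le\Big(\frac{dr}{ds}\Big)^2\le1-\frac{2\mu}r .
\end{equation}
These are the inequalities behind the Lipschitz estimates of \cite{LS}. Without symmetry, $W$ takes the place of $(dr/ds)^2$. The next proposition is known \cite{BrayMiao,Miao}. We include the proof to show how each half of \eqref{pinch-sym} is used.

\begin{prop}\label{prop-pinch}
Let $g$ be an asymptotically flat metric of mass $m$ on $\rr^3$, and let $K$ be a compact smooth domain with connected boundary $\Sigma$. If $\Sc\ge0$ outside $K$ and $W(\Sigma)<1$, then
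\begin{equation}
m\ge\Big(1-\sqrt{W(\Sigma)}\Big)\Capa(K).
\end{equation}
\end{prop}

\begin{proof}
We use the following facts from \cite[Sections 1, 4, 5 and 7]{HI}. The strictly minimizing hull of $K$ has a connected $C^{1,1}$ boundary $\Sigma_0$ with $W_0:=W(\Sigma_0)\le W(\Sigma)$. The weak inverse mean curvature flow from $\Sigma_0$ is a proper locally Lipschitz function $u$, which we take to be zero on the hull. Its level sets $\Sigma_t$ have area $e^t|\Sigma_0|$, and $H=|\nabla u|$ on almost all of them. Finally,
\begin{equation}\label{pinch}
\mu:=m_H(\Sigma_0)\le m_H(\Sigma_t)\le m .
\end{equation}

Let $r_0=r(\Sigma_0)$ and define the area radius function $r=r_0e^{u/2}$. The first inequality in \eqref{pinch} says that $W(\Sigma_t)\le1-2\mu/r$. By the Cauchy--Schwarz inequality, $\int_{\Sigma_t}H\le8\pi r\sqrt{1-2\mu/r}$. The coarea formula then gives
\begin{equation}
\frac1{4\pi}\int|\nabla F(r)|^2\le\int_{r_0}^\infty F'(r)^2\,r^2\sqrt{1-\frac{2\mu}r}\,dr
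\end{equation}
for functions $F$ of one variable. The right side is the energy of $F$ in the Schwarzschild space of mass $\mu>0$. For
\[
F(r)=\frac{\sqrt{1-2\mu/r}-\sqrt{W_0}}{1-\sqrt{W_0}}
\]
it equals $\mu/(1-\sqrt{W_0})$. Hence $(1-\sqrt{W_0})\Capa(K)\le\mu$, and the second inequality in \eqref{pinch} completes the proof.
\end{proof}

\section{Mass Estimates}

Here we trap the mass between two energies and deduce Theorems~\ref{thm-hawking} and~\ref{thm-adm}.

\subsection{Upper and lower bounds}

Fix $(M,g,N)\in\Stat_\Omega$.

\begin{lem}\label{lem-upper}
Let $f$ be a locally Lipschitz function that vanishes on $\partial M$ and outside some $M_j$, with $f=1+O_1(|x|^{-1})$ on $E$. Then
\begin{equation}
4\pi m\le\int_M|\nabla f|^2+qf^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $\Delta N=qN$, in the interior of $M$ we have
\begin{equation}
|\nabla f|^2+qf^2=N^2\Big|\nabla\frac fN\Big|^2+\Div\Big(\frac{f^2}N\nabla N\Big).
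\end{equation}
Near $\partial M$, the function $N$ is comparable to the distance to $\partial M$. So $f^2/N\to0$ there, and the horizon contributes no flux. By \eqref{AF}, the flux at infinity is $4\pi m$.
\end{proof}

\begin{lem}\label{lem-lower}
The constants of Section~\ref{potentials} satisfy $A+B\le m$.
\end{lem}

\begin{proof}
The metric $\varphi^4g$ is scalar-flat, has minimal boundary, and has mass $m-2A$. The function $\psi/\varphi$ is harmonic for this metric. If $M$ is diffeomorphic to $\rr^3$ minus a ball, then the boundary has capacity $B-A$ in this metric, and the lemma is Proposition~\ref{prop-pinch} with $W=0$.

In general we use the doubling argument of \cite{BM,Bray} and the following form of the Positive Mass Theorem \cite{SY,Witten}: on a complete oriented $3$-manifold without boundary, with a $C^2$ metric of nonnegative scalar curvature, every asymptotically flat end has nonnegative mass, whatever the other ends may be. See \cite{BC} for this generality, and also \cite{LLU}.

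Suppose that $\partial M\neq\emptyset$, and let $(\hat M,\hat g)$ be the double of $M$. The metric $\hat g$ is $C^2$ because $\partial M$ is totally geodesic. Define $\Phi=(\varphi+\psi)/2$ on $M$ and $\Phi=(\varphi-\psi)/2$ on its mirror image. On $\partial M$ we have $\partial_\nu\varphi=0$, $\psi=0$ and $\partial_\nu^2\psi=\Delta\psi=0$. So $\Phi$ is a $C^2$ solution of $\Delta\Phi=V\Phi$, and $\Phi\ge0$ by \eqref{order}. If $\partial M=\emptyset$, take $(\hat M,\hat g)=(M,g)$ and $\Phi=\varphi=\psi$.

For $t>0$, the metric $\big((\Phi+t)/(1+t)\big)^4\hat g$ is complete. Its scalar curvature is nonnegative because $(-\Delta+V)(\Phi+t)=tV\ge0$. Its mass at $E$ is $m-(A+B)/(1+t)$, which must therefore be nonnegative. Now let $t\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-hawking}}

Consider a star contained in $K$, and write $C=\Capa(K)$. Let $w$ be the continuous function that vanishes on $K$, is harmonic outside $K$, and tends to $1$ at infinity. Then $\int|\nabla w|^2=4\pi C$, and the flux of $\nabla w$ at infinity is also $4\pi C$. Both theorems about stars rest on the following estimate.

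\begin{thm}\label{thm-precise}
Let $(M,g,N)\in\Stat_\Omega$ be a star contained in $K$. Let $m_0=m-2A$ be the mass of the scalar-flat metric $\varphi^4g$, and define
\begin{equation}
Z=\frac{k-1}{4\pi}\int_M\Big|\nabla\varphi-\frac AC\nabla w\Big|^2+\int_M(\Omega\rho-\tr p)\,\varphi^2 .
\end{equation}
Then $m>0$, $m_0\ge0$, $Z>0$, and
\begin{equation}\label{precise}
m+\frac{m_0}{2k}+\frac Z{k^2}\le\frac{2\Omega}{1+2\Omega}\,C .
\end{equation}
\end{thm}

\begin{proof}
Here $\varphi_j=\varphi=\psi$ and $B=A$, so Lemma~\ref{lem-lower} gives $m_0\ge0$. Put
\[
a=\frac AC,\qquad \tau=\frac mC,\qquad D=\frac1{4\pi}\int|\nabla\varphi|^2,
\]
\[
T=\frac1{4\pi}\int|\nabla\varphi-a\nabla w|^2,\qquad S=\frac1{4\pi}\int(kV-q)\varphi^2 .
\]
Then $S\ge0$ and $Z=(k-1)T+S$. Since $\varphi$ is harmonic outside $K$ and $w$ vanishes on $K$, we have $\int\nabla\varphi\cdot\nabla w=4\pi A$. Together with \eqref{Aj}, this gives
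\begin{equation}\label{ids}
D=a^2C+T,\qquad \frac1{4\pi}\int q\varphi^2=k(A-D)-S .
\end{equation}
Since $V\not\equiv0$, equation \eqref{Aj} shows that $A>D\ge a^2C$. Thus $0<a<1$ and $m\ge2A>0$. If $T$ were zero, then $\nabla\varphi$ would vanish on $K$, and so would $V\varphi=\Delta\varphi$. Hence $T>0$ and $Z>0$.

We apply Lemma~\ref{lem-upper} to
\begin{equation}\label{test1}
f=\alpha\varphi+(1-\alpha)w,\qquad \alpha=\frac1{1+(k-1)a}\ge\frac1k .
\end{equation}
On $K$ we have $f=\alpha\varphi$, and outside $K$ we have $q=0$. Using \eqref{ids},
\begin{align*}
m&\le\alpha^2\big(kA-(k-1)D-S\big)+2\alpha(1-\alpha)A+(1-\alpha)^2C\\
&=C\Big[\big(1-\alpha(1-a)\big)^2+\alpha^2ka(1-a)\Big]-\alpha^2Z .
\end{align*}
Our choice of $\alpha$ gives $1-\alpha(1-a)=\alpha ka$, so the bracket equals $\alpha ka$. In terms of the increasing function $G(t)=kt/(1+(k-1)t)$, we have shown that
\[
\tau+\frac{\alpha^2Z}{C}\le G(a).
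\]
Let $\tau_*=(k-2)/(k-1)=2\Omega/(1+2\Omega)$. Then
\begin{equation}\label{chain}
G(\tau/2)-G(a)+\frac{\alpha^2Z}C\le G(\tau/2)-\tau=\frac{(k-1)\tau}{2+(k-1)\tau}\,(\tau_*-\tau).
\end{equation}
The left side is positive, because $\tau/2-a=m_0/(2C)\ge0$ and $Z>0$. Therefore $\tau<\tau_*<1$, and the right side is at most $\tau_*-\tau$. Finally, $G'\ge1/k$ on $[0,1]$, so the left side of \eqref{chain} is at least $m_0/(2kC)+Z/(k^2C)$. This proves \eqref{precise}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hawking}]
Since $2m_H(\Sigma)/r(\Sigma)=1-W(\Sigma)$, we must show that $\sqrt{W(\Sigma)}>(1+2\Omega)^{-1}$. We have $\sqrt{W(\Sigma)}\ge1-m/C$. This follows from Proposition~\ref{prop-pinch} if $W(\Sigma)<1$, and from $m>0$ otherwise. By Theorem~\ref{thm-precise}, $1-m/C>(1+2\Omega)^{-1}$.
\end{proof}

\begin{rmrk}
If $\sqrt{W(\Sigma)}\le(1+2\Omega)^{-1}+\delta$, the same argument gives
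\[
\frac{m_0}{2k}+\frac{Z}{k^2}\le\delta C .
\]
So in the near-equality case, $g$ is conformal to a scalar-flat metric of almost zero mass. In an integral sense, the conformal factor has almost no gradient on $K$ and the pressure is almost as large as \eqref{energy} allows. These are the features of the thin shells in Example~\ref{ex-shell}.
\end{rmrk}

\subsection{Estimates for the electrostatic radius}

\begin{proof}[Proof of Theorem~\ref{thm-adm}]
The first inequality is contained in Theorem~\ref{thm-precise}. For the second, let $\nu$ be the outward normal of $K$. Both $N$ and $w$ are harmonic outside $K$, so Green's identity gives
\begin{equation}\label{average}
\int_{\partial K}N\,\partial_\nu w=4\pi(C-m).
\end{equation}
The function $(w^2-w)/2$ vanishes on $\partial K$ and has Laplacian $|\nabla w|^2$ outside $K$. Green's identity for this function and $N$ gives
\begin{equation}
\int N|\nabla w|^2=2\pi C+\frac12\int_{\partial K}N\,\partial_\nu w=2\pi(2C-m).
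\end{equation}
For any $f$ of finite energy as in the definition of $r_e(K)$, it follows that
\begin{equation}
(4\pi C)^2=\Big(\int\nabla f\cdot\nabla w\Big)^2\le2\pi(2C-m)\int\frac{|\nabla f|^2}N .
\end{equation}
Hence $r_e(K)\ge2C^2/(2C-m)$, and
\[
\frac{2m}{r_e(K)}\le1-\Big(1-\frac mC\Big)^2<1-\frac1{(1+2\Omega)^2}.\qedhere
\]
\end{proof}

\begin{rmrk}
By \eqref{average}, the first inequality in \eqref{adm} says that the average of $N$ over $\partial K$, with respect to harmonic measure from infinity, exceeds $(1+2\Omega)^{-1}$. For $\Omega=1$, this extends the classical bound $N^{-1}-1<2$ on the surface redshift.
\end{rmrk}

\section{Black Hole Hair}

\subsection{An integral estimate}

We now allow horizons, additional ends, and matter of noncompact support.

\begin{thm}\label{thm-integral}
If $(M,g,N)\in\Stat_\Omega$ and $\rho\not\equiv0$, then $\int_M\rho\varphi^2<\infty$ and
\begin{equation}\label{integral}
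\int_Mh^2\rho\,\varphi^2\ \ge\ \int_M\psi^2\rho\,\varphi^2\ >\ \frac1{1+2\Omega}\int_M\rho\,\varphi^2 .
\end{equation}
\end{thm}

Theorem~\ref{thm-hair} follows, since \eqref{integral} is impossible if $h^2\le(1+2\Omega)^{-1}$ wherever $\rho>0$.

\begin{proof}
The finiteness follows from \eqref{Aj} and monotone convergence, and the first inequality follows from \eqref{order}. For the second, we apply Lemma~\ref{lem-upper} to the product
\begin{equation}\label{test2}
f=\psi\varphi_j .
\end{equation}
Since $\Delta\psi=V\psi$,
\begin{equation}
|\nabla f|^2+Vf^2=\psi^2|\nabla\varphi_j|^2+\Div(\varphi_j^2\,\psi\nabla\psi).
\end{equation}
The last term integrates to $4\pi B$. Using $q\le kV$, we obtain
\begin{equation}
4\pi m\le4\pi B+\int\psi^2|\nabla\varphi_j|^2+(k-1)\int V\psi^2\varphi_j^2 .
\end{equation}
Subtracting \eqref{Aj} and rearranging,
\begin{equation}
4\pi(m-A_j-B)+\int(1-\psi^2)|\nabla\varphi_j|^2\le\int V\varphi_j^2\big((k-1)\psi^2-1\big).
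\end{equation}
Let $j\to\infty$, using Fatou's lemma on the left and dominated convergence on the right. By Lemma~\ref{lem-lower},
\begin{equation}\label{final}
\int(1-\psi^2)|\nabla\varphi|^2\le\int V\varphi^2\big((k-1)\psi^2-1\big).
\end{equation}
Since $V\not\equiv0$, the function $\varphi$ is not constant, and $\psi<1$ by the strong maximum principle. So the left side of \eqref{final} is positive. As $V=2\pi\rho$ and $k-1=1+2\Omega$, this proves \eqref{integral}.
\end{proof}

\subsection{Scalar fields}

\begin{proof}[Proof of Corollary~\ref{cor-scalar}]
Let $X:M\to(Y,\gamma)$ be the field, and let $P\ge0$ be the potential. Then
\begin{equation}
\rho=\tfrac12|dX|^2+P(X),\qquad p=X^*\gamma-\rho g .
\end{equation}
Hence $\tr p=-\frac12|dX|^2-3P(X)\le0$, and the triple lies in $\Stat_0$. Since $h\le1$, Theorem~\ref{thm-hair} forces $\rho\equiv0$. So $X$ is constant, $P(X)=0$ and $p=0$. The last assertion is now the theorem of Bunting and Masood-ul-Alam \cite{BM} that a vacuum static triple with one end and nonempty boundary is a Schwarzschild exterior.
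\end{proof}

\section{Further Remarks}

We first show that the constants are optimal. We then consider surfaces inside the matter, compare Theorem~\ref{thm-hair} with the rotationally symmetric result, and pose an open problem.

\subsection{Rotationally Symmetric Examples}

Let $\Omega>0$. As in \cite{LS}, we specify a metric by its Hawking mass function. If $\mu(r)$ is smooth and nondecreasing, then wherever $2\mu(r)<r$, the metric
\begin{equation}
g=\Big(1-\frac{2\mu(r)}r\Big)^{-1}dr^2+r^2g_{S^2}
\end{equation}
has $\rho=\mu'/(4\pi r^2)\ge0$. Any choice of $N$ then determines $p$ through \eqref{einstein}. That thin shells are extremal is due to Andr\'easson \cite{Andreasson}, who also realized them with Vlasov matter \cite{Andreasson-shells}.

\begin{example}\label{ex-shell}
The constants in Theorems~\ref{thm-hawking} and~\ref{thm-adm} cannot be improved.
\end{example}

\begin{proof}
Fix $y$ with $(1+2\Omega)^{-1}<y<1$, and let $m=(1-y^2)/2$. For small $\eta>0$, take $\mu=0$ on $[0,1]$ and $\mu=m$ on $[1+\eta,\infty)$. Let $\sigma(r)$ be the integral of $\rho$ over the ball of area radius $r$. Define $N$ by
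\[
r^2\frac{dN}{ds}=\frac{m\,\sigma(r)}{\sigma(\infty)},\qquad \lim_{r\to\infty}N=1,
\]
where $s$ is radial arclength. Then $N=\sqrt{1-2m/r}$ for $r\ge1+\eta$, so the spacetime is vacuum there. As $\eta\to0$, we have $N\to y$ uniformly on $K=\{r\le1+\eta\}$, and
\[
\sigma(\infty)\to\int_0^m(1-2t)^{-1/2}\,dt=1-y .
\]
By \eqref{basic},
\[
\rho+\tr p=\frac{m}{\sigma(\infty)N}\,\rho .
\]
The coefficient tends to $(1+y)/(2y)<1+\Omega$ on $K$. So for small $\eta$ we have a star in $\Stat_\Omega$. The ratios $2m_H(\partial K)/r(\partial K)$ and $2m/r_e(K)$ tend to $1-y^2$, and $m/\Capa(K)$ tends to $1-y$. Now let $y$ decrease to $(1+2\Omega)^{-1}$.
\end{proof}

\begin{example}\label{ex-hair}
The constant in Theorem~\ref{thm-hair} cannot be improved.
\end{example}

\begin{proof}
We place a light shell with no radial pressure, known as an Einstein cluster, around a black hole. Fix $r_1>2$ with $1-2/r_1>(1+2\Omega)^{-1}$. Take $\mu=1$ on $[2,r_1]$ and $\mu=1+\eta$ on $[r_1+\eta,\infty)$. Define $N$ by
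\[
\frac{N'}{N}=\frac{\mu}{r(r-2\mu)},\qquad \lim_{r\to\infty}N=1 .
\]
The spacetime is vacuum away from the shell and has a nondegenerate horizon at $r=2$. Computing $\Delta N$ gives $\tr p=\rho\,\mu/(r-2\mu)$. Since $1/(r_1-2)<\Omega$, the triple lies in $\Stat_\Omega$ for small $\eta$. The metric is Schwarzschild of mass $1$ for $r\le r_1$, and by \eqref{pinch-sym} its ratio to that metric tends uniformly to $1$ for $r\ge r_1$ as $\eta\to0$. Hence $h\to\sqrt{1-2/r_1}$ on the support of $\rho$, and this limit can be taken arbitrarily close to $(1+2\Omega)^{-1/2}$.
\end{proof}

\subsection{Surfaces Inside the Matter}

Andr\'easson's theorem also covers symmetric spheres inside the star, provided that the radial pressure is nonnegative. This part extends to convex level sets of $N$, with a factor that measures their roundness.

\begin{prop}\label{prop-interior}
Let $(M,g,N)\in\Stat_\Omega$, and let $\Sigma$ be the connected boundary of a compact domain in the interior of $M$, with outward normal $\nu$. Suppose that on $\Sigma$ the function $N$ is constant, $p(\nu,\nu)\ge0$, and the mean curvature $H$ and Gauss curvature $\kappa$ are positive. Let $H_0$ be the mean curvature of the isometric embedding of $\Sigma$ in $\rr^3$, and put
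\[
\xi=\frac{\int_\Sigma H}{\int_\Sigma H_0},\qquad \theta=\frac{2\int_\Sigma\sqrt\kappa}{\int_\Sigma H_0}.
\]
Then $(1+2\Omega)\xi^2-(2+2\Omega)\xi+\theta^2\le0$.
\end{prop}

For a symmetric sphere, $\theta=1$ and $\xi^2=1-2m_H/r$. The conclusion then gives $\xi\ge(1+2\Omega)^{-1}$, which is Andr\'easson's bound.

\begin{proof}
Let $\beta=\partial_\nu N/N$, and let $\mathrm{II}$ be the second fundamental form of $\Sigma$. By \eqref{einstein} and the Gauss equation,
\[
0\le8\pi p(\nu,\nu)=\det\mathrm{II}-\kappa+H\beta .
\]
Since $\det\mathrm{II}\le H^2/4$, we get $\beta\ge\kappa/H-H/4$. By \eqref{basic}, the function $v=(N/N|_\Sigma)^{1/k}$ satisfies $\Delta v\le Vv$. So $v^4g$ has nonnegative scalar curvature on the domain. It induces the same metric on $\Sigma$, with mean curvature
\[
H+\frac{4\beta}k\ge\frac{k-1}kH+\frac{4\kappa}{kH}>0 .
\]
Y.\ Shi and L.-F.\ Tam \cite{ST} proved that if a compact $3$-manifold has nonnegative scalar curvature, and its boundary has positive Gauss and mean curvature, then the total mean curvature is at most $\int H_0$. Since $\int\kappa/H\ge(\int\sqrt\kappa)^2/\int H$, we conclude that $(k-1)\xi+\theta^2/\xi\le k$.
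\end{proof}

\subsection{Contrasting with the Area Radius}

The bound of \cite{NQS} is stated in terms of area radius, while Theorem~\ref{thm-hair} is stated in terms of $h$. For $\Omega=1$ they single out the same sphere in Schwarzschild space, but our estimate does not directly give theirs. The appended Schwarzschild spaces of \cite{LS} show why. If a cylinder of length $L$ is attached to the horizon of the Schwarzschild space of mass $m$, then $h$ rises to $L/(L+4m)$ along the cylinder while the area radius stays fixed.

Without symmetry, we do not expect an area bound for all surfaces enclosing the hair. Heuristically, a very light ring of matter near the equator of the photon sphere can be enclosed, together with the horizon, by a surface smaller than the photon sphere. Thin rings similarly suggest that $r_e(K)$ cannot be replaced by $r(\partial K)$ in Theorem~\ref{thm-adm}. We have not constructed such examples.

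\subsection{An Open Problem}

Theorem~\ref{thm-hawking} treats all connected surfaces that enclose the matter, while Proposition~\ref{prop-interior} treats only special surfaces inside it. The remaining case seems to require the positivity of the whole pressure tensor, which we have not used.

\begin{question}
Let $(M,g,N)\in\Stat_1$ be a star whose pressure tensor is nonnegative definite, as it is for Vlasov matter. Does every closed connected surface $\Sigma\subset M$ satisfy $2m_H(\Sigma)/r(\Sigma)\le8/9$?
\end{question}

\end{document}
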